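\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\Ga}{\Gamma}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\cF}{\mathcal F}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\0}{{\tt0}}
\newcommand{\1}{{\tt1}}
\newcommand{\ov}{\overline}
\newcommand{\ti}{\widetilde}

\begin{document}

\title[Finitely presented models of $\Homeo_+(S^1)$]{Finitely presented simple groups with the homology of $\Homeo_+(S^1)$}
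\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely presented simple groups of homeomorphisms of the circle whose inclusion in $\Homeo_+(S^1)$ is an isomorphism on integral homology. Their cohomology is therefore the polynomial ring on the Euler class. They are $T$-type forest-skein groups, and reconstructing their action on the circle tells infinitely many of them apart.
\end{abstract}

\maketitle

\section*{Introduction}

This article shows that a finitely presented simple group of circle homeomorphisms can have exactly the homology of the group of all orientation-preserving ones. Our examples are forest-skein groups. \textit{They are defined directly by homeomorphisms, and the forest-skein formalism is used only in the last section.}

\subsection*{Forest-skein groups and the circle}
Jones proposed Richard Thompson's group $T$ as a discrete substitute for the diffeomorphism group of the circle in conformal field theory; \cite{Jones17}. Pursuing this idea, Brothier introduced the \emph{forest-skein (FS) groups} $G^F\subset G^T\subset G^V$, built from coloured trees modulo skein relations; \cite{Brothier22}. Brothier and Seelig proved that the derived subgroup of $G^T$ is simple exactly when a certain canonical action is faithful. They then showed that in this case the theorems of McCleary and Rubin recover an action on a cyclically ordered space from the abstract group; \cite{BS-simple,BS-rigid}. For a countable category this space is the circle. Such a simple group thus comes with a preferred embedding in $\Homeo_+(S^1)$, and one may ask how good a substitute for the ambient group it can be.

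\subsection*{Homological models}
All groups in this article are discrete. Call a subgroup a \emph{homological model} of a group if the inclusion is an isomorphism on integral homology. The homeomorphism group of the Cantor space has a finitely presented simple model, namely Thompson's group $V$, since both groups are acyclic; \cite{ST94,SW19}.

For the circle, Thurston proved that $H^*(\Homeo_+(S^1);\Z)=\Z[e]$, where $e$ is the Euler class; \cite{Thurston74}. Thompson's group $T$ is \emph{not} a model. Ghys and Sergiescu computed its homology and found a second class in degree two, the discrete Godbillon--Vey class, given by a finite sum over breakpoints; \cite{GS87}. This class disappears if one closes the group under infinite products, as in Mather's acyclicity argument \cite{Mather71}; see \cite{FLM23} for a countably singular version of $F$ in this spirit. However, the products must be nested to every depth, and no finite generating set is then in sight. Finitely presented simple circle groups which are not piecewise affine appear in \cite{Lodha19,BHM24,BS-projective}. To our knowledge no finitely presented model of $\Homeo_+(S^1)$ was known.

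\begin{mainthm}[finitely presented models of $\Homeo_+(S^1)$]\label{theo:A}
There are explicit groups $\Ga_n$, for $n\geqslant1$, with $T\subset\Ga_n\subset\Homeo_+(S^1)$ and the following properties.
\begin{enumerate}
\item \textnormal{(Simplicity and finiteness).} Each $\Ga_n$ is simple and finitely presented.
\item \textnormal{(Homology).} The inclusion $\Ga_n\subset\Homeo_+(S^1)$ is an isomorphism on integral homology in all degrees. In particular, $H^*(\Ga_n;\Z)=\Z[e]$.
\item \textnormal{(Forest-skein structure).} Each $\Ga_n$ is the $T$-type group of an Ore FS category with faithful canonical action.
\item \textnormal{(Parameter is remembered).} If $\Ga_n\simeq\Ga_m$, then $n=m$.
\end{enumerate}
\end{mainthm}

Homology cannot distinguish these groups. For item (4) we compare germ groups of rigid actions, which is the method of \cite{BS-rigid}.

\begin{maincor}\label{cor:B}
Let $\Ga$ be any of the groups $\Ga_n$.
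\begin{enumerate}
\item The group of lifts of $\Ga$ to the real line is finitely presented and acyclic. It is the universal central extension of $\Ga$.
\item Every flat oriented topological circle bundle over a closed oriented manifold is cobordant to one with holonomy in $\Ga$. Two flat $\Ga$-bundles that are cobordant as flat topological bundles are cobordant as flat $\Ga$-bundles.
\end{enumerate}
\end{maincor}

\subsection*{One relation containing infinitely many}
To obtain the right homology we close $F$ under an operator $A$ that repeats a homeomorphism along a geometric sequence of intervals. We then add an operator $D$, defined by a context-free grammar that refers to itself. The homeomorphism $D[g]$ displays, on disjoint intervals, a copy of $w[g]$ for \emph{every} composite $w$ of the operators, $D$ included. A single relation $D[r]=1$ thus contains all the relations $w[r]=1$. They can be read off only modulo the centre, and the homology computation shows that the resulting central kernel is finitely generated.

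Packing many relations into few goes back to Higman \cite{Higman61}. The usual device is to make an endomorphism inner, as for the finitely presented acyclic groups of \cite{BDH80}. It is not available here, because our operators multiply the components of the support. Sources of the other ingredients are given where they are used.

\section{Preliminaries}\label{sec:prelim}

\subsection{Thompson's groups}
A binary word $u$ determines a standard dyadic interval $I_u\subset[0,1]$ and an increasing affine bijection $\lambda_u:[0,1]\to I_u$. Two words are \emph{comparable} if one is a prefix of the other. We identify $S^1$ with $[0,1]/(0\sim1)$. A \emph{dyadic arc} is a closed arc with two distinct dyadic endpoints. For a group $\Ga$ acting on $S^1$ we write $\Ga_J$ for the subgroup of elements supported in $J$.

Thompson's groups $F\subset T$ are finitely presented, and $F$ is the stabiliser of $0$ in $T$; see \cite{CFP96}. We write $\rho\in T$ for the half-turn, and $\alpha\in F$ for the element sending $I_{\0\0},I_{\0\1},I_\1$ affinely to $I_\0,I_{\1\0},I_{\1\1}$. We use two standard facts freely.
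\begin{itemize}
\item $T$ is transitive on cyclically ordered $k$-tuples of dyadic points. In particular, $T=F\cup F\rho F$.
\item Finitely many increasing maps $x\mapsto2^kx+r$ (with $r$ dyadic) between disjoint dyadic arcs, which respect the cyclic order, extend to an element of $T$. If all the arcs lie in the interior of a dyadic arc $J$ and their linear order is respected, then the extension can be chosen in $T_J$.
\end{itemize}

\subsection{Acyclic groups}
A group $\Lambda$ is \emph{pseudo-mitotic}, or \emph{binate}, if for each finitely generated subgroup $\Lambda'$ there are morphisms $\psi_0,\psi_1:\Lambda'\to\Lambda$, conjugate by an element of $\Lambda$, such that $\psi_1(\Lambda')$ commutes with $\Lambda'$ and $\psi_0(h)=h\psi_1(h)$ for all $h\in\Lambda'$.

\begin{theorem}\cite{Mather71,Varadarajan85,Berrick89}\label{theo:acyclic}
Pseudo-mitotic groups are acyclic. So is the group $\Homeo_c(\R)$ of compactly supported homeomorphisms of the line.
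\end{theorem}

\subsection{Forest-skein groups and reconstruction}
An \emph{FS category} consists of the binary forests with interior vertices coloured by a given set, modulo \emph{skein relations}, which are pairs of trees with equally many leaves. It is \emph{Ore} if it is left-cancellative and has common right multiples. Then $G^F$ is the group of fractions $s\circ s'^{-1}$ of trees, and $G^T$ is obtained by allowing a cyclic permutation of the leaves in the middle. Let $\fQ$ be the set of leaves of all trees, a leaf being identified with its leftmost descendant in any larger tree. The \emph{canonical action} is the extension of the action on $\fQ$ to a completion. It is faithful if and only if $G^F$ acts faithfully on $\fQ$. See \cite{BS-rigid} for details.

The \emph{germ group} of an action at a point $x$ is the stabiliser of $x$ modulo the elements that are trivial near $x$. Any group of circle homeomorphisms containing $T$ is locally dense, so Rubin's theorem \cite[Cor.~3.5]{Rubin89} gives the following.

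\begin{theorem}\label{theo:Rubin}
An isomorphism between two subgroups of $\Homeo_+(S^1)$ containing $T$ is induced by a homeomorphism of $S^1$. In particular, they have the same germ groups up to isomorphism.
\end{theorem}

\section{The groups}\label{sec:groups}

\subsection{Repeating a homeomorphism along a language}
Let $L$ be a non-empty set of pairwise incomparable binary words. For $g\in\Homeo_+([0,1])$ let $L[g]$ be the homeomorphism equal to $\lambda_ug\lambda_u^{-1}$ on $I_u$ for each $u\in L$, and to the identity elsewhere. The map $g\mapsto L[g]$ is an injective endomorphism, and $L[L'[g]]=LL'[g]$. We identify a word $u$ with the set $\{u\}$.

Fix nine distinct \emph{code words} $a,a',b,b',d,d_\0,d_\1,d_A,d_D$ of the form $\0^5\1m\1$ with $m\in\{\0,\1\}^4$. They have length $11$, and:
\begin{enumerate}
\item[(C1)] no non-empty proper suffix of a code word is a prefix of a code word;
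\item[(C2)] their intervals are pairwise disjoint and contained in $(0,1)$.
\end{enumerate}
Let $A,B,D$ be the smallest sets of binary words satisfying
\begin{gather*}
A=a\cup a'A,\qquad B=b\cup b'B,\\
D=d\ \cup\ d_\0D\0\ \cup\ d_\1D\1\ \cup\ d_ADA\ \cup\ d_DDD.
\end{gather*}
We call $a,a'$ the code words of $A$, we call $b,b'$ those of $B$, and the other five those of $D$. Put $\Sigma=\{\0,\1,A,D\}$.

Each of $A,B,D$ consists of pairwise incomparable words. For $D$ argue by induction on length. Two comparable words begin with the same code word. If it is $d_\sigma$, then their $D$-factors are comparable, hence equal, and then so are their $\sigma$-factors. We obtain the identities
\begin{equation}\label{eq:rules}
\begin{gathered}
A[g]=a[g]\cdot a'A[g],\qquad B[g]=b[g]\cdot b'B[g],\\
D[g]=d[g]\cdot\prod_{\sigma\in\Sigma}d_\sigma D\sigma[g].
\end{gathered}
\end{equation}

{\bf From now on fix a finitely presented subgroup $Q\subset F$.} The group $Q$ and the language $B$ serve only to produce non-isomorphic examples.

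\begin{definition}
A \emph{letter} is an element $w[f]$ or $wB[q]$ with $w\in\Sigma^*$, $f\in F$ and $q\in Q$. The formal word $w$ (resp.~$wB$) is its \emph{address}. Let $G$ be the group generated by the letters, and let $G^0\lhd G$ be the subgroup of elements that are trivial near $0$ and $1$. Set
$$\Ga:=\langle G,\rho\rangle\subset\Homeo_+(S^1).$$
We write $\Ga_n$ for $\Ga$ when $Q\simeq\Z^n$ is generated by the $\1^i\0[\alpha]$ with $0\leqslant i<n$.
\end{definition}

By construction $\sigma[G]\subset G$ for all $\sigma\in\Sigma$. Each letter preserves the dyadic points. A letter lies in $F$ if its address is binary, and in $G^0$ otherwise. Hence $G=FG^0$.

\subsection{A presentation with operators}
We show that the obvious identities are the only ones.

\begin{definition}[formal cover]
Consider a group morphism $p:\ov G\to G$ together with
\begin{itemize}
\item a subgroup of $\ov G$ that $p$ identifies with $F$;
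\item a morphism $Q\to\ov G$ lifting $q\mapsto B[q]$;
\item for each $\sigma\in\Sigma$, an endomorphism of $\ov G$ lifting $g\mapsto\sigma[g]$.
\end{itemize}
We keep the notation $B[q]$ and $\sigma[g]$ for the lifts, so that letters make sense in $\ov G$. We call $p$ a \emph{formal cover} if the letters generate $\ov G$ and, for all $g,h\in\ov G$:
\begin{enumerate}
\item[(R1)] $\0[g]$ and $\1[h]$ commute;
\item[(R2)] $\0[F],\1[F]\subset F$, and conjugation by $\alpha$ sends $\0\0[g]$, $\0\1[g]$, $\1[g]$ to $\0[g]$, $\1\0[g]$, $\1\1[g]$;
\item[(R3)] the identities \eqref{eq:rules} hold, with $g\in Q$ in the one for $B$.
\end{enumerate}
\end{definition}

The identity of $G$ is a formal cover. In this subsection $p:\ov G\to G$ is an arbitrary one. By (R1), $u[g]$ and $v[h]$ commute for incomparable binary words $u,v$.

\begin{lemma}\label{lem:covariance}
If $f\in F$ maps $I_u$ affinely onto $I_v$, then $f\,u[g]\,f^{-1}=v[g]$ for all $g\in\ov G$.
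\end{lemma}

\begin{proof}
There is a tree pair for $f$ in which $u$ and $v$ are corresponding leaves. Two trees with the same number of leaves are joined by a sequence of rotations. So it suffices to treat a rotation $f=y[\alpha]$ at a vertex $y$ of a tree having $u$ as a leaf. Either $u$ is incomparable with $y$ and (R1) applies, or $u$ begins with $y\0\0$, $y\0\1$ or $y\1$ and we apply the endomorphism $y[\,\cdot\,]$ to (R2).
\end{proof}

The \emph{binary part} of a letter is the longest prefix of its address lying in $\{\0,\1\}^*$. A \emph{layer} is a finite product of letters with pairwise incomparable binary parts. A layer is of one of three kinds.
\begin{itemize}
\item It is \emph{degenerate} if it is empty or is one letter with empty address. It then lies in $F$.
\item It is a \emph{$Y$-layer}, where $Y\in\{A,B,D\}$, if it is one letter whose address begins with $Y$.
\item Otherwise all its addresses begin with a bit.
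\end{itemize}
A non-degenerate layer can be \emph{halved}, that is, written $X=\0[X^\0]\,\1[X^\1]$ for layers $X^\0,X^\1$. To do so, expand $X$ by (R3) if it is a $Y$-layer, then sort the letters by their first bit and delete that bit.

An \emph{expression of length $m$} for $g\in\ov G$ is a factorisation $g=fX_1\cdots X_m$ with $f\in F$ and layers $X_i$.

\begin{lemma}\label{lem:halving}
\begin{enumerate}
\item A product of $m$ layers and of any number of elements of $F$ has an expression of length $m$.
\item Let $g=fX_1\cdots X_m$ with no $X_i$ degenerate, and suppose that $p(g)$ fixes $1/2$. Then $g=\0[g^\0]\,\1[g^\1]$, where $g^j=f^jX_1^j\cdots X_m^j$ for some $f^\0,f^\1\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) it suffices to rewrite $Xf$ as $f'X'$. Halve $X$ repeatedly along the range tree of $f$, stopping at degenerate layers. This gives $X=f_0\prod_vv[X^v]$, where $f_0\in F$ collects the degenerate layers and $v$ runs over some of the leaves. By Lemma~\ref{lem:covariance}, the conjugate $f^{-1}\big(\prod_vv[X^v]\big)f$ is a layer $X'$. Thus $Xf=f_0fX'$.

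For (2), each $p(X_i)$ fixes $1/2$. Hence so does $f$, and $f=\0[f^\0]\,\1[f^\1]$. Now apply (R1).
\end{proof}

In particular, every element has an expression, and an expression with a degenerate layer can be shortened.

\begin{proposition}[presentation with operators]\label{prop:formal}
Every formal cover is an isomorphism.
\end{proposition}

\begin{proof}
Surjectivity is clear. Let $g=fX_1\cdots X_m$ satisfy $p(g)=1$. Let $\tau$ be the number of distinct non-empty prefixes of the addresses occurring in $X_1,\dots,X_m$, viewed as words over $\{\0,\1,A,B,D\}$. We prove that $g=1$ by induction on $(m,\tau)$, ordered lexicographically. The case $m=0$ is clear, and we may assume that no layer is degenerate.

\vspace{2mm}
{\it Case 1: all addresses begin with a bit.} The halves $g^\0$ and $g^\1$ act trivially and have smaller $\tau$. So they are trivial, and so is $g$.

\vspace{2mm}
{\it Case 2: all layers are $Y$-layers for the same $Y$.} Then $g=f\cdot Y[h]$. Here $h\in Q$ if $Y=B$, and otherwise $h$ is a product of $m$ letters with smaller $\tau$. If $p(h)\neq1$, then the support of $Y[p(h)]=f^{-1}$ has infinitely many components, which is impossible in $F$. So $p(h)=1$ and $f=1$. It follows that $h=1$, by induction or because $Q\subset F$.

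\vspace{2mm}
{\it Case 3: for some $Y$, one layer is a $Y$-layer and another is not.} Halve $g$ repeatedly down to depth $11$, stopping at any vertex where a layer becomes degenerate. This gives $g=\prod_vv[g^v]$ with $p(g^v)=1$. If a layer of $g^v$ is degenerate, then $g^v=1$ by induction on $m$. It remains to consider a vertex $c$ of depth $11$ at which no layer is degenerate.

A $Y$-layer is not empty at $c$, so $c$ is a code word of $Y$. A $Y'$-layer with $Y'\neq Y$ would be empty at $c$. Hence the addresses in each layer that is not a $Y$-layer begin with a bit.

Suppose that a letter of such a layer has binary part $y$, with $y$ a proper prefix of $c$. Then $y$ is non-empty, and at the vertex $y$ the layer consists of this letter alone, with $y$ deleted from its address. If the remaining address is empty, the layer is degenerate. If not, the letter is expanded into letters beginning with code words, and by (C1) the layer is empty at $c$. Both are excluded.

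So the letters of these layers that contribute to $g^c$ are those whose address begins with $c$, and there is at least one. They lose the prefix $c$, which lowers the number of prefixes by at least $11$. In the $Y$-layers each address $Yw$ becomes $\theta w$, where $\theta$ has length at most $2$ and depends only on $c$. This raises the number of prefixes by at most $1$. Thus $g^c$ has smaller $\tau$ and is trivial.
\end{proof}

\subsection{Stabilisers}
Apply Lemma~\ref{lem:halving} to $\ov G=G$ and to an expression of minimal length. We find that the stabiliser of $1/2$ in $G$ is $\0[G]\times\1[G]$. Iterating gives the following.

\begin{corollary}\label{cor:split}
Let $u_1,\dots,u_k$ be the leaves of a binary tree. The subgroup of $G$ fixing the endpoints of all the $I_{u_i}$ is $\prod_iu_i[G]$. In particular, $u[G]$ is the group of all elements of $G$ supported in $I_u$.
\end{corollary}

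\begin{proposition}\label{prop:circle}
\begin{enumerate}
\item The group $\Ga$ is the quotient of $G*_FT$ by the relations $\rho\,\0[g]\,\rho=\1[g]$ for $g\in G$. The stabiliser of $0$ in $\Ga$ is $G$.
\item Near a dyadic point, every element of $\Ga$ agrees with an element of $T$.
\item The pointwise stabiliser of $k\geqslant2$ dyadic points is the product of the groups $\Ga_J$ over the $k$ arcs $J$ they bound. Each $\Ga_J$ is conjugate to $d[G]$ by an element of $T$.
\item If the interiors of two dyadic arcs $J,J'$ cover $S^1$, then $\Ga_J$ and $\Ga_{J'}$ generate $\Ga$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Proof of item (1).} Let $\Ga'$ be the quotient in question. It maps onto $\Ga$. Any $g\in G$ can be written $g=f\,\0[g']\,\1[g'']$ with $f\in F$. So in $\Ga'$ we have
$$\rho g\rho=(\rho f\rho)\,\1[g']\,\0[g'']\in TG\subset G\cup G\rho G.$$
Hence $G\cup G\rho G$ is a subgroup, necessarily all of $\Ga'$. Elements of $G\rho G$ move the point $0$, and $G$ acts faithfully. Both assertions follow.

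{\it Proof of items (2) and (3).} Use the transitivity of $T$ to reduce to the stabiliser $G$ of $0$. Then apply $G=FG^0$ and Corollary~\ref{cor:split}, respectively.

{\it Proof of item (4).} The subgroup generated by $T_J$ and $T_{J'}$ is transitive on dyadic points. So it suffices to consider $g\in\Ga$ fixing a given dyadic point $x\notin J'$. By (2), after multiplying by an element of $T_J$ we may assume that $g$ is trivial on a neighbourhood $U$ of $x$. Some $t\in T_J$ satisfies $t(U)\supset S^1\setminus J'$, and then $tgt^{-1}\in\Ga_{J'}$.
\end{proof}

\section{Homology and simplicity}\label{sec:homology}

\subsection{The compactly supported subgroup}

\begin{proposition}\label{prop:G0}
The group $G^0$ is acyclic. In particular, it is perfect.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:split}, each finitely generated subgroup of $G^0$ is conjugate into $a[G]$ by an element of $F\cap G^0$. On $a[G]$ define
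$$\psi_0(a[g])=A[g]\quad\text{and}\quad\psi_1(a[g])=a'A[g].$$
The image of $\psi_1$ commutes with $a[G]$, and $\psi_0(h)=h\psi_1(h)$ by \eqref{eq:rules}. An element of $F\cap G^0$ that agrees with $\lambda_{a'}$ on $I_a\cup I_{a'}$ conjugates $\psi_0$ to $\psi_1$. Thus $G^0$ is pseudo-mitotic and Theorem~\ref{theo:acyclic} applies.
\end{proof}

\subsection{Comparison with all homeomorphisms}
We use the complex of fat points of Monod and Nariman \cite[Sec.~4]{MN23}, together with a dyadic subcomplex.

\begin{theorem}\label{theo:homology}
The inclusion $\Ga\subset\Homeo_+(S^1)$ is an isomorphism on integral homology. Each group $H_k(\Ga;\Z)$ is finitely generated.
\end{theorem}

\begin{proof}
A \emph{frame} is the germ at $0$ of an orientation-preserving embedding $(-\varepsilon,\varepsilon)\to S^1$. Its \emph{base} is the image of $0$. Call a frame \emph{dyadic} if its base is dyadic and it is affine on each side of $0$, with slopes that are powers of $2$.

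Let $Z_k$ be the set of $(k+1)$-tuples of frames with pairwise distinct bases, and let $Z_k'\subset Z_k$ consist of the tuples of dyadic frames. Deleting entries gives augmented chain complexes $\Z Z'_\bullet\subset\Z Z_\bullet$. Both are exact: a cycle involves finitely many frames, and prefixing a dyadic frame with a new base yields a chain that it bounds.

The group $\Homeo_+(S^1)$ acts on $Z_\bullet$, and $\Ga$ preserves $Z'_\bullet$ by Proposition~\ref{prop:circle}(2). In both cases two tuples lie in the same orbit exactly when their bases have the same cyclic order. So the inclusion identifies the two complexes of coinvariants, which have finite rank in each degree.

The stabiliser of a tuple consists of the elements that are trivial near its bases. In $\Homeo_+(S^1)$ it is isomorphic to $\Homeo_c(\R)^{k+1}$. In $\Ga$ it is isomorphic to $(G^0)^{k+1}$, by items (1) and (3) of Proposition~\ref{prop:circle}. These groups are acyclic. By Shapiro's lemma, each of our complexes is thus a resolution of $\Z$ by modules with no higher homology. Its coinvariants therefore compute the homology of the group, compatibly with the inclusion.
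\end{proof}

\subsection{Simplicity}
The argument is the classical one of Higman and Epstein; see \cite{Epstein70}.

\begin{proposition}\label{prop:simple}
The group $\Ga$ is simple.
\end{proposition}

\begin{proof}
Let $x\neq1$ belong to a normal subgroup $N$, and choose a dyadic arc $J$ disjoint from $x(J)$. For $g,h\in\Ga_J$ the commutator of $gxg^{-1}x^{-1}$ and $h$ equals the commutator of $g$ and $h$. So $N$ contains the derived subgroup of $\Ga_J$. As $G^0$ is perfect, $N$ contains $\Ga_{J'}$ for every dyadic arc $J'$ in the interior of $J$. By items (3) and (4) of Proposition~\ref{prop:circle} we get $N=\Ga$.
\end{proof}

\section{Finite presentation}\label{sec:fp}

\subsection{Finite generation}
Let $P$ be the finitely generated group $\langle F,B[Q]\rangle$. The commutator argument below is of the kind used for alternating full groups in \cite{Nekrashevych19}.

\begin{proposition}\label{prop:fg}
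The group $G$ is generated by $P$ and $D[P]$.
\end{proposition}

\begin{proof}
Let $G_*=\langle P,D[P]\rangle$. Call binary words \emph{separated} if their intervals are pairwise disjoint and contained in $(0,1)$. For separated $u,v$ put
$$N=\{g\in G: u[g]\in G_*\}\quad\text{and}\quad E=\{g\in G: u[g]\,v[g]^{-1}\in G_*\}.$$
As $F\subset G_*$, these sets do not depend on $u,v$. The set $N$ is a subgroup contained in $E$, and $E$ is closed under inverses. If $g\in G^0$, then $u[g]$ is conjugate to $g$ by an element of $F$. Hence $N$ contains $F$, $B[Q]$ and $D[P]$.

\vspace{2mm}
{\it Claim 1: If $D[g]\in E$, then $g\in E$ and $D\sigma[g]\in E$ for all $\sigma\in\Sigma$.}
\vspace{2mm}

Write \eqref{eq:rules} as $D[g]=\prod_cc[g_c]$, where $c$ runs over the code words of $D$. We must show that each $g_c$ is in $E$. Fix $c$ and put $y=uD[g]\cdot vD[g]^{-1}\in G_*$. By (C2), the interval $I_{uc}$ has a neighbourhood that avoids $I_v$ and the other intervals $I_{uc'}$. Choose $t\in F$ supported in this neighbourhood and mapping $I_{uc}$ affinely onto some $I_{u'}$ disjoint from $I_{uc}$. Then
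$$yty^{-1}t^{-1}=uc[g_c]\cdot u'[g_c]^{-1},$$
which proves the claim.

The set of $g$ with $D[g]\in E$ therefore contains $P$ and is stable under the four operators. So it contains all letters, and by Claim 1 so does $E$.

\vspace{2mm}
{\it Claim 2: We have $N=G$.}
\vspace{2mm}

Let $g,h\in E$ and let $u,v,v'$ be separated. Conjugation by $u[g]v[g]^{-1}$ sends $u[x]$ to $u[gxg^{-1}]$, so $g$ normalises $N$. The commutator of $u[g]v[g]^{-1}$ and $u[h]v'[h]^{-1}$ is $u[ghg^{-1}h^{-1}]$, so $ghg^{-1}h^{-1}\in N$. Since $E$ generates $G$, the subgroup $N$ is normal with abelian quotient. It thus contains the perfect group $G^0$. It also contains $F$, so $N=FG^0=G$.

\vspace{2mm}
Every element of $G^0$ is conjugate by $F$ into $u[G]$, which lies in $G_*$ by Claim 2. Hence $G=FG^0=G_*$.
\end{proof}

\subsection{An endomorphic presentation}
Choose finite presentations of $F$ and $Q$. Let $S_0$ consist of the generators of $F$ and of the $B[q]$ for $q$ a generator of $Q$, and put $S=S_0\cup D[S_0]$. Let $\Phi$ be the free group on $S$ and let $K$ be the kernel of $\Phi\twoheadrightarrow G$. For $\sigma\in\Sigma$ choose an endomorphism $\ti\sigma$ of $\Phi$ lifting $\sigma[\,\cdot\,]$. Note that $\ti\sigma(K)\subset K$.

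The next lemma says that $G$ has a finite ascending $L$-presentation in the sense of Bartholdi \cite{Bartholdi03}.

\begin{lemma}\label{lem:L}
There is a finite set $R\subset K$ with the following property. If $M\lhd\Phi$ satisfies $R\subset M\subset K$ and $\ti\sigma(M)\subset M$ for all $\sigma\in\Sigma$, then $M=K$.
\end{lemma}

\begin{proof}
Let $R$ consist of
\begin{itemize}
\item the defining relators of $F$, and those of $Q$ written in the symbols $B[q]$;
\item the relators equating the symbol $D[s]$ with $\ti D(s)$, for $s\in S_0$;
\item the instances of (R1), (R2), (R3) in which all variables are generators.
\end{itemize}
The $\ti\sigma$ descend to $\ov G=\Phi/M$, which is generated by letters. Property (R1) and the inclusions in (R2) pass from generators to all elements. Given (R1), each remaining identity equates two group morphisms, so it also holds everywhere. Thus $\ov G\to G$ is a formal cover, and $M=K$ by Proposition~\ref{prop:formal}.
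\end{proof}

\subsection{Reading off the relations}

\begin{theorem}\label{theo:fp}
The group $\Ga$ is finitely presented.
\end{theorem}

\begin{proof}
Let $\Psi\supset\Phi$ be the free group on $S\cup\{\rho\}$. We construct a finitely presented quotient $H$ of $\Psi$ that is a central extension of $\Ga$. We begin with three choices.

\vspace{2mm}
{\it The factors of $D$.} Let $\psi_d:\Phi\to\Phi$ be a lift of $d[\,\cdot\,]$. For $\sigma\in\Sigma$ let $r_\sigma\in\Phi$ represent an element of $F$ that agrees with $\lambda_{d_\sigma}$ on the intervals of the code words, and put
$$\psi_{d_\sigma}(W)=r_\sigma\,\ti D(\ti\sigma(W))\,r_\sigma^{-1}\qquad(W\in\Phi).$$
Thus for each code word $c$ of $D$ we have a morphism $\psi_c$. If $W$ represents $g$, then $\psi_c(W)$ represents the factor of $D[g]$ supported in $I_c$.

{\it Adapted generating sets.} For each such $c$ choose dyadic arcs $J_c,J_c'$ whose interiors cover $S^1$, such that $J_c$ is disjoint from $I_c$ and $J'_c$ is disjoint from the other four intervals $I_{c'}$. By Propositions~\ref{prop:circle}(4) and~\ref{prop:fg}, there are finite sets $U_c,U_c'\subset\Psi$ that represent elements of $\Ga_{J_c}$ and $\Ga_{J'_c}$, respectively, and whose images together generate $\Ga$.

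{\it Conjugators.} For $\sigma\in\Sigma$ the group $\sigma[G]$ is supported in $I_\0$ or in $I_\1$, as all code words begin with $\0$. Let $t_\sigma\in\Psi$ represent an element of $T$ that agrees with $\lambda_d$ on this half of the circle.

\vspace{2mm}
Let $H$ be the quotient of $\Psi$ by the following finitely many relations, all of which hold in $\Ga$. Here $s,s'$ range over $S$, and $c\neq c'$ range over the code words of $D$.
\begin{enumerate}
\item[(H1)] A finite presentation of $T$ on $\rho$ and the generators of $F$, and $\rho\,\ti\0(s)\,\rho=\ti\1(s)$.
\item[(H2)] $W=1$ and $\ti D(W)=1$ for $W\in R$.
\item[(H3)] $\psi_c(s)$ commutes with $\psi_{c'}(s')$, and $\ti D(s)=\prod_c\psi_c(s)$.
\item[(H4)] The elements of $U_c$ commute with $\psi_c(s)$, those of $U'_c$ commute with $\psi_{c'}(s)$, and each generator of $\Psi$ equals a chosen word in $U_c\cup U'_c$.
\item[(H5)] $t_\sigma\,\ti\sigma(s)\,t_\sigma^{-1}=\psi_d(\ti\sigma(s))$ for $\sigma\in\Sigma$.
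\end{enumerate}
All the maps involved are morphisms on $\Phi$. So the commutation relations in (H3) and (H4), and then the equalities in (H3) and (H5), hold in $H$ with arbitrary elements of $\Phi$ in place of $s,s'$.

\vspace{2mm}
{\it Claim 1: If $W\in\Phi$ and $\ti D(W)$ is central in $H$, then each $\psi_c(W)$ is central in $H$.}
\vspace{2mm}

The element $\psi_c(W)$ commutes with $U_c$. It also commutes with $U'_c$, because
$$\psi_c(W)=\ti D(W)\prod_{c'\neq c}\psi_{c'}(W)^{-1}.$$
These two sets generate $H$.

\vspace{2mm}
{\it Claim 2: For every $W\in K$ the element $\psi_d(W)$ is central in $H$.}
\vspace{2mm}

Let $M$ be the set of $W\in K$ such that $\ti D(W)$ is central in $H$. It is a normal subgroup of $\Phi$, and it contains $R$ by (H2). If $W\in M$, then $\psi_{d_\sigma}(W)$ is central by Claim 1. Hence so is its conjugate $\ti D(\ti\sigma(W))$, which means that $\ti\sigma(W)\in M$. Lemma~\ref{lem:L} gives $M=K$. Now apply Claim 1 with $c=d$.

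\vspace{2mm}
{\it Claim 3: The kernel $C$ of $H\twoheadrightarrow\Ga$ is central.}
\vspace{2mm}

The normal closure in $\Phi$ of $R$ and the four subgroups $\ti\sigma(K)$ satisfies the hypotheses of Lemma~\ref{lem:L}, so it equals $K$. The elements of $R$ are trivial in $H$. Those of $\ti\sigma(K)$ are central, by (H5) and Claim 2. Hence the image of $K$ in $H$ is central. By (H1) and Proposition~\ref{prop:circle}(1), the quotient of $H$ by this image is $\Ga$. This proves the claim.

\vspace{2mm}
The five-term sequence of the central extension gives an exact sequence
$$H_2(\Ga;\Z)\to C\to H_1(H;\Z).$$
The first group is finitely generated by Theorem~\ref{theo:homology}, and the last because $H$ is finitely generated. So $C$ is finitely generated, and $\Ga=H/C$ is finitely presented.
\end{proof}

\section{Forest-skein structure and classification}\label{sec:classification}

\subsection{The forest-skein category}

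\begin{proposition}\label{prop:FS}
There is a cancellative Ore FS category with faithful canonical action whose $F$-type and $T$-type groups are $G$ and $\Ga$.
\end{proposition}

\begin{proof}
Take $G$ as the set of colours, and realise the caret of colour $g$ as the homeomorphism $[0,2]\to[0,1]$, $x\mapsto g(x/2)$. By composing and juxtaposing, a forest with $r$ roots and $l$ leaves is realised as a homeomorphism $[0,l]\to[0,r]$. Let $\cF$ be the FS category whose skein relations are all pairs of trees with the same realisation. A forest of $\cF$ is determined by its realisation, so $\cF$ is cancellative.

Call a forest \emph{plain} if all its colours are trivial. Recall that $G$ contains $F$, $\0[G]$ and $\1[G]$. Hence the trees with $l\geqslant2$ leaves are exactly the maps $g\circ t$, where $g\in G$ and $t$ is any fixed plain tree with $l$ leaves. Say that a tree \emph{marks} the images of the integers. Every finite set of dyadic points containing $0$ and $1$ is the set marked by some tree.

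Suppose that $s$ marks the points marked by $s'=g'\circ t'$, and at least one more between any two consecutive ones. Choose a plain forest $h$ whose $i$th tree has as many leaves as $s$ has inside the $i$th leaf of $s'$. Then $g'^{-1}\circ s\circ(t'\circ h)^{-1}$ lies in $G$ and fixes the points marked by $t'$. By Corollary~\ref{cor:split} it splits along the leaves of $t'$. Thus $s=s'\circ h'$, where $h'$ is $h$ with its roots recoloured. So $\cF$ has common right multiples.

Realising fractions now identifies $G^F$ with $G$ and $G^T$ with $\Ga$. Sending the $j$th leaf of $s$ to $s(j-1)$ identifies $\fQ$ equivariantly with the dyadic points of $S^1$. Hence the canonical action is faithful.
\end{proof}

\subsection{Computation of germ groups}
Let $\beta$ be the point with binary expansion $b'b'b'\cdots$, which is the fixed point of $\lambda_{b'}$.

\begin{proposition}\label{prop:germs}
The germ group of $\Ga$ at $\beta$ is $\Z\times Q$. At a point outside the $T$-orbit of $\beta$, the germ group is trivial, is $\Z$, is $\Z^2$, or contains a copy of $G$.
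\end{proposition}

\begin{proof}
At dyadic points the germ group is $\Z^2$, by Proposition~\ref{prop:circle}(2). The $T$-orbit of a non-dyadic point consists of the points whose expansion has the same tail, and germ groups are isomorphic along orbits.

Call a non-dyadic point $y$ \emph{wild} if there is $w\in\Sigma^*$ such that $y$ lies in no interval $I_u$ with $u\in w$, while each neighbourhood of $y$ contains one. In this case, sending $g$ to the germ of $w[g]$ embeds $G$ in the germ group at $y$.

\vspace{2mm}
{\it Claim: No point in the $T$-orbit of $\beta$ is wild.}
\vspace{2mm}

Let $y$ be wild for $w$. Read its expansion from the left while rewriting $w$. If $w$ begins with a bit, we read that bit and delete it. If $w$ begins with $A$ or $D$, the next eleven digits form one of the code words of that symbol, and we rewrite the symbol as in \eqref{eq:rules}. Since $y$ is wild the process never stops. Steps of the first kind shorten $w$, so code words of $A$ or $D$ occur infinitely often in the expansion. But by (C1) the only code word occurring in $b'b'b'\cdots$ is $b'$. This proves the claim.

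\vspace{2mm}
Now let $O$ be a $T$-orbit of non-dyadic points containing no wild point. Near $y\in O$, each letter is trivial or agrees with some $u[f]$ or $uB[q]$, where $u$ is a binary word. Such a map agrees near $y$ with an element of $T$, except possibly when it is $uB[q]$ and $y=\lambda_u(\beta)$. So $O$ is $\Ga$-invariant.

If $\beta\notin O$, then all germs at points of $O$ are affine, and the germ groups are trivial or infinite cyclic. At $\beta$, the germ group is generated by the germs of $B[Q]$ and the germs of elements of $T$ fixing $\beta$. The latter are the powers of $\lambda_{b'}$, as $b'$ is not a proper power. They commute with the germs of $B[Q]$ by \eqref{eq:rules}. Finally, $B[q]$ preserves each interval $I_{b'^jb}$ while $\lambda_{b'}$ shifts them. So the germ of $\lambda_{b'}^kB[q]$ is trivial only if $k=0$ and $q=1$.
\end{proof}

\subsection{Proofs of the main results}

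\begin{proof}[Proof of Theorem~\ref{theo:A}]
Item (1) is Proposition~\ref{prop:simple} and Theorem~\ref{theo:fp}. Item (2) is Theorem~\ref{theo:homology} combined with Thurston's computation \cite{Thurston74}. Item (3) is Proposition~\ref{prop:FS}. Since $G$ is non-abelian, Proposition~\ref{prop:germs} shows that the largest rank of an abelian germ group of $\Ga_n$ is $n+1$. Item (4) follows from Theorem~\ref{theo:Rubin}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The group $\ti\Ga$ of lifts is the central extension of $\Ga$ by $\Z$ with class $e$, so it is finitely presented. We have $H_1(\Ga;\Z)=0$, and cap product with $e$ is an isomorphism $H_k(\Ga;\Z)\to H_{k-2}(\Ga;\Z)$ for all $k\geqslant2$. By the Gysin sequence $\ti\Ga$ is acyclic, and a central extension with vanishing $H_1$ and $H_2$ is universal.

For item (2), the map of classifying spaces induced by $\Ga\subset\Homeo_+(S^1)$ is a homology isomorphism. By the Atiyah--Hirzebruch spectral sequence it is an isomorphism on oriented bordism.
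\end{proof}

\begin{remark}
\begin{enumerate}
\item Items (1) to (3) of Theorem~\ref{theo:A} hold for every finitely presented $Q\subset F$. For trivial $Q$, the group $\Ga$ is generated by $T$ and just two further homeomorphisms, namely the images under $D$ of two generators of $F$.
\item The category of Proposition~\ref{prop:FS} has infinitely many colours. We do not know whether $\Ga$ also arises from a finite skein presentation.
\item All homology groups of $\Ga$ are finitely generated, but we do not know whether $\Ga$ is of type $\mathtt F_\infty$.
\end{enumerate}
\end{remark}

\section*{Index of notations}
\begin{itemize}
\item $F\subset T$ are Thompson's groups, $\rho$ is the half-turn and $\alpha$ is the basic rotation of trees;
\item $I_u$ is the dyadic interval of the word $u$, and $\lambda_u:[0,1]\to I_u$ is its affine chart;
\item $L[g]$ is the homeomorphism repeating $g$ on the intervals $I_u$ with $u\in L$;
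\item $A,B,D$ are the three languages, and $\Sigma=\{\0,\1,A,D\}$;
\item $Q$ is a finitely presented subgroup of $F$;
\item $G$ is the group generated by the letters, and $G^0$ is its subgroup of elements trivial near $0$ and $1$;
\item $\Ga=\langle G,\rho\rangle$, written $\Ga_n$ when $Q\simeq\Z^n$;
\item $\Ga_J$ is the subgroup of elements supported in the arc $J$;
\item $\Phi/K$ is a presentation of $G$, and $\ti\sigma$ is a lift to $\Phi$ of the operator $\sigma$.
\end{itemize}

\begin{thebibliography}{BHM24}

\bibitem[Bar03]{Bartholdi03} L.~Bartholdi. Endomorphic presentations of branch groups. \emph{J. Algebra} 268 (2003), 419--443.

\bibitem[BDH80]{BDH80} G.~Baumslag, E.~Dyer, and A.~Heller. The topology of discrete groups. \emph{J. Pure Appl. Algebra} 16 (1980), 1--47.

\bibitem[BHM24]{BHM24} J.~Belk, J.~Hyde, and F.~Matucci. Finite germ extensions. arXiv:2407.03149.

\bibitem[Ber89]{Berrick89} A.~J. Berrick. Universal groups, binate groups and acyclicity. In \emph{Group theory (Singapore, 1987)}, de Gruyter, 1989.

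\bibitem[Bro22]{Brothier22} A.~Brothier. Forest-skein groups I: between Vaughan Jones' subfactors and Richard Thompson's groups. Preprint, 2022.

\bibitem[BS24a]{BS-simple} A.~Brothier and R.~Seelig. Forest-skein groups III: simplicity. Preprint, 2024.

\bibitem[BS24b]{BS-rigid} A.~Brothier and R.~Seelig. McCleary--Rubin reconstruction for simple forest-skein groups. Preprint, 2024.

\bibitem[BS25]{BS-projective} A.~Brothier and R.~Seelig. Finitely presented simple groups with no piecewise projective actions. arXiv:2512.18943.

\bibitem[CFP96]{CFP96} J.~W. Cannon, W.~J. Floyd, and W.~R. Parry. Introductory notes on Richard Thompson's groups. \emph{Enseign. Math.} 42 (1996), 215--256.

\bibitem[Eps70]{Epstein70} D.~B.~A. Epstein. The simplicity of certain groups of homeomorphisms. \emph{Compositio Math.} 22 (1970), 165--173.

\bibitem[FLM23]{FLM23} F.~Fournier-Facio, C.~L\"oh, and M.~Moraschini. Bounded cohomology and binate groups. \emph{J. Aust. Math. Soc.} 115 (2023). arXiv:2111.04305.

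\bibitem[GS87]{GS87} \'E.~Ghys and V.~Sergiescu. Sur un groupe remarquable de diff\'eomorphismes du cercle. \emph{Comment. Math. Helv.} 62 (1987), 185--239.

\bibitem[Hig61]{Higman61} G.~Higman. Subgroups of finitely presented groups. \emph{Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.

\bibitem[Jon17]{Jones17} V.~F.~R. Jones. Some unitary representations of Thompson's groups $F$ and $T$. \emph{J. Comb. Algebra} 1 (2017), 1--44.

\bibitem[Lod19]{Lodha19} Y.~Lodha. A finitely presented infinite simple group of homeomorphisms of the circle. \emph{J. London Math. Soc.} 100 (2019). arXiv:1710.06220.

\bibitem[Mat71]{Mather71} J.~N. Mather. The vanishing of the homology of certain groups of homeomorphisms. \emph{Topology} 10 (1971), 297--298.

\bibitem[MN23]{MN23} N.~Monod and S.~Nariman. Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups. \emph{Invent. Math.} 232 (2023). arXiv:2111.04365.

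\bibitem[Nek19]{Nekrashevych19} V.~Nekrashevych. Simple groups of dynamical origin. \emph{Ergodic Theory Dynam. Systems} 39 (2019), 707--732.

\bibitem[Rub89]{Rubin89} M.~Rubin. On the reconstruction of topological spaces from their groups of homeomorphisms. \emph{Trans. Amer. Math. Soc.} 312 (1989), 487--538.

\bibitem[ST94]{ST94} V.~Sergiescu and T.~Tsuboi. A remark on homeomorphisms of the Cantor set. In \emph{Geometric study of foliations (Tokyo, 1993)}, World Scientific, 1994.

\bibitem[SW19]{SW19} M.~Szymik and N.~Wahl. The homology of the Higman--Thompson groups. \emph{Invent. Math.} 216 (2019), 445--518.

\bibitem[Thu74]{Thurston74} W.~Thurston. Foliations and groups of diffeomorphisms. \emph{Bull. Amer. Math. Soc.} 80 (1974), 304--307.

\bibitem[Var85]{Varadarajan85} K.~Varadarajan. Pseudo-mitotic groups. \emph{J. Pure Appl. Algebra} 37 (1985), 205--213.

\end{thebibliography}

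\end{document}
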